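\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,xspace}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\triv}{\{1\}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}
\newcommand{\hgt}{\mathop{\rm ht}\nolimits}

\begin{document}

\title[Commensurated subgroups of non-archimedean lattices]{The commensurated subgroups of a lattice in a non-archimedean semisimple group}
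\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis--Zimmer conjecture for all irreducible lattices of higher rank in products of $p$-adic simple groups: the only commensurated subgroups are those cut out by compact open subgroups of the factors. The same holds over non-archimedean local fields of any characteristic, for uniform and non-uniform lattices, when no simple factor has rank one. As a consequence, the totally disconnected locally compact groups in which such a lattice has dense image are determined up to compact normal subgroups.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is \defbold{commensurated} if it meets each of its conjugates in a subgroup of finite index. Such subgroups are exactly the preimages of compact open subgroups under homomorphisms from $\Gamma$ to totally disconnected locally compact (\tdlc) groups. They are the main route by which the structure theory of locally compact groups bears on discrete groups.

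The work of Caprace--Monod \cite{CM11} and the essentially chief series of Reid--Wesolek \cite{RW18} break a compactly generated \tdlc group into compact groups, discrete groups and finitely many large chief factors. To understand the commensurated subgroups of a given finitely generated group, one has to decide which large factors can occur in its completions. The central problem of this kind dates from the late 1970s. Margulis and Zimmer conjectured that an $S$-arithmetic group of higher rank has no commensurated subgroups other than the finite ones and the $S'$-arithmetic ones for $S'\subseteq S$; see \cite{SW13}. The conjecture strengthens Margulis's normal subgroup theorem.

The first cases are due to Venkataramana \cite{Ve87}. Shalom--Willis \cite{SW13} treated Chevalley groups over number fields, and Shalom--Venkataramana--Willis \cite{SVW26} have settled all non-uniform irreducible lattices in real groups of higher rank. Fisher--Mj--van Limbeek \cite{FMvL} deal with commensurated subgroups that are assumed to be normal in a lattice.

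This paper concerns lattices in groups over \emph{non-archimedean} fields. In characteristic zero these are always cocompact and contain no non-trivial unipotent elements. There is a further obstacle. The strategy of \cite{SW13} is to show that every action of $\Gamma$ on a \tdlc group preserves a compact open subgroup. That statement is false here, as the action of $\Gamma$ on its ambient group shows. We know of no earlier result that decides the conjecture for a cocompact lattice in a non-archimedean group.

\subsection{Statement of results}
Throughout, $H=\prod_{i\in I}H_i$ is a finite product with $H_i=\mathbf{H}_i(k_i)$, where $k_i$ is a non-archimedean local field and $\mathbf{H}_i$ is a simply connected, absolutely almost simple, isotropic $k_i$-group. The \defbold{rank} of $H$ is the sum of the $k_i$-ranks. For $I_0\subseteq I$, put $H_{I_0}:=\prod_{i\in I_0}H_i$. A lattice in $H$ is \defbold{irreducible} if it projects densely to $H_{I_0}$ whenever $I_0\neq I$.

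\begin{defn}
A subgroup of a lattice $\Gamma\leq H$ is \defbold{standard} if it is commensurate with $\Gamma\cap(H_{I_0}\times K)$ for some $I_0\subseteq I$ and some compact open subgroup $K$ of $H_{I\setminus I_0}$.
\end{defn}

Standard subgroups are commensurated. The choices $I_0=\emptyset$ and $I_0=I$ give the finite subgroups and the subgroups of finite index.

\begin{thm}[See Theorem~\ref{thm:main}]\label{thmintro:main}
Let $\Gamma$ be an irreducible lattice in $H$, where $H$ has rank at least two. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item every $k_i$ has characteristic zero; or
\item every $H_i$ has rank at least two.
\end{enumerate}
Then every commensurated subgroup of $\Gamma$ is standard.
\end{thm}

By strong approximation, the theorem has the following arithmetic form.

\begin{cor}
Let $\mathbf{G}$ be a simply connected, absolutely almost simple group over a global field $F$, and let $S$ be a finite set of places, containing the archimedean ones, such that $\mathbf{G}$ has $S$-rank at least two. Suppose either that $F$ is a number field and $\mathbf{G}$ is compact at every archimedean place, or that $F$ is a function field and $\mathbf{G}$ has rank one at no place of $S$. Then the Margulis--Zimmer conjecture holds for every $S$-arithmetic subgroup of $\mathbf{G}(F)$.
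\end{cor}

This covers, for instance, the arithmetic lattices in products of trees that come from definite quaternion algebras. Vertex stabilizers of an action on a connected locally finite graph are commensurated, so for simple $H$ we obtain a dichotomy.

\begin{cor}
Let $\Gamma$ be a lattice in $H$, where $|I|=1$ and $H$ has rank at least two. Then every commensurated subgroup of $\Gamma$ is finite or of finite index, and every action of $\Gamma$ on a connected locally finite graph has finite stabilizers or finite orbits.
\end{cor}

In particular, no unexpected chief factor appears in a completion of $\Gamma$.

\begin{thm}[See Corollary~\ref{cor:dense}]
Let $\Gamma$ be as in Theorem~\ref{thmintro:main} and let $\Gamma\to G$ be a homomorphism with dense image to a \tdlc group. Then either $G$ is discrete and the kernel is finite, or $G$ has a compact normal subgroup $C$ such that $G/C\simeq H_{I_1}/\mathrm{Z}(H_{I_1})$ for some $I_1\subsetneq I$.
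\end{thm}

The main step is a substitute for the fixed point property of Shalom--Willis. In case (b) it reads as follows.

\begin{thm}[See Theorem~\ref{thm:outer}]
Let $\Gamma$ be as in Theorem~\ref{thmintro:main}(b), acting by automorphisms on a second countable \tdlc group $M$. Suppose that a subgroup of $\Gamma$ with unbounded and Zariski dense projection to every $H_i$ preserves a compact open subgroup of $M$. Then $\Gamma$ preserves a compact open subgroup of $M$.
\end{thm}

The proof studies the growth of $\log[U:U\cap\gamma(U)]$, for $U$ compact open in $M$, as $\gamma$ follows a typical singular geodesic. The growth rate turns out to be the rate at which Haar measure is scaled on a closed subgroup of $M$ attached to the endpoint of the geodesic. The spectral gap of a Levi subgroup makes this scaling equal to a character, up to the coboundary of a function $f\in L^2(\Gamma\backslash H)$. Now an element of $\Gamma$ that preserves $U$ is a \emph{shortcut}: it covers distance in $H$ at no cost in index. A detour in the Levi directions does not change the endpoint of the geodesic, and we show that such detours can be steered through enough shortcuts to pay for themselves. If the growth rate is positive, this is incompatible with $f$ being square integrable. Once the rate is zero, property (T) or a relative form of it completes the argument.

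\begin{rmk}
We do not treat non-compact archimedean factors, factors of rank one in positive characteristic, or infinite sets of places.
\end{rmk}

\section{Preliminaries}

\subsection{Notations and generalities}
Locally compact groups are second countable, and unitary representations are continuous. From now on, $\Gamma\leq H$ satisfies the hypotheses of Theorem~\ref{thmintro:main}. We write $X:=\Gamma\backslash H$. The invariant probability measure on $X$ is $m$, and $\Eb$ denotes integration against $m$. The letter $C$ stands for a constant which may change from line to line.

Fix a compact open symmetric generating set of $H$, and let $|h|$ be the least $n\geq 1$ such that $h$ is a product of at most $n$ generators.

\subsection{Background on \tdlc groups}
For $\Lambda$ commensurated in $\Gamma$, the \defbold{Schlichting completion} is the closure of the image of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$. It is a \tdlc group, and the closure of the image of $\Lambda$ is a compact open subgroup with preimage $\Lambda$; see \cite[\S3]{SW13}.

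The \defbold{discrete residual} $\Res(N)$ of a \tdlc group $N$ is the intersection of its open normal subgroups.

\begin{thm}[Caprace--Monod, {\cite[Theorems A and F, Corollary 4.1, Proposition 5.4]{CM11}}]\label{thm:CM}
Let $N$ be a compactly generated \tdlc group.
\begin{enumerate}[(1)]
\item The group $N/\Res(N)$ has a compact open normal subgroup.
\item If $N$ is not compact and has no infinite discrete quotient, then $\Res(N)$ has a finite, non-zero number of maximal proper closed normal subgroups, and the corresponding topologically simple quotients are neither compact nor discrete.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:invariant}
Let a group $B$ act on a \tdlc group $M$ by automorphisms preserving Haar measure. If $B$ fixes a unit vector of $L^2(M)$, then $B$ preserves a compact open subgroup of $M$.
\end{lem}
\begin{proof}
The coefficient of this vector in the left regular representation of $M$ is a $B$-invariant continuous function that vanishes at infinity and equals $1$ at the identity. Hence $B$ preserves a compact identity neighborhood. If $V$ is a compact open subgroup inside this neighborhood, then $[b(V):b(V)\cap V]$ is bounded for $b\in B$. By the theorem of Schlichting and Bergman--Lenstra \cite{BL89}, $B$ preserves a subgroup commensurate with $V$. The closure of that subgroup is compact and open.
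\end{proof}

For a subgroup $S$ and compact open subgroups $K,K'$ of $M$, put
\[
i_S(K,K'):=\log[S\cap K:S\cap K\cap K'],\qquad b_S(K,K'):=i_S(K',K)-i_S(K,K').
\]
The index here counts the cosets of $K\cap K'$ in $K$ that meet $S$. Thus $i_S$ increases with $S$, is unchanged when $S$ is replaced by $\ol{S}$, and passes to the limit along increasing unions and along decreasing intersections of closed subgroups. If $S$ is closed with Haar measure $\nu$, then $b_S(K,K')=\log\bigl(\nu(S\cap K')/\nu(S\cap K)\bigr)$, so
\[
b_S(K,K')+b_S(K',K'')=b_S(K,K'').
\]

\subsection{Semisimple groups and their lattices}
The following facts will be used freely.

\begin{prop}\label{prop:facts}\
\begin{enumerate}[(1)]
\item \textup{(\cite{Ma91})} The group $\Gamma$ is finitely generated and has Zariski dense projection to each $H_i$. Its normal subgroups are finite or of finite index, and its subgroups of finite index have finite abelianization. A factor of rank at least two has property (T). In case (a), $\Gamma$ is cocompact and virtually torsion-free.
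\item \textup{(\cite{LMR00})} The word length of $\gamma\in\Gamma$ is at most $C|\gamma|$.
\item \textup{(Howe--Moore, \cite{HM79})} The coefficients of a unitary representation of $H_i$ without non-zero invariant vectors vanish at infinity.
\end{enumerate}
\end{prop}

Let $r$ be the rank of $H$. Choose a maximal split torus, and let $A\simeq\Zb^r$ be the group obtained by evaluating its cocharacters at uniformizers. Let $P\geq A$ be a minimal parabolic subgroup, and let $V^-$ be the unipotent radical of the opposite parabolic. The \defbold{dominant} elements form the monoid $A^+$ of those $b\in A$ for which $v\mapsto bvb\inv$ expands no root subgroup of $V^-$. Choose $a_1,\dots,a_r\in A^+$ spanning the edges of this cone. Each $a_j$ lies in one factor $H_i$, and each $b\in A^+$ has the form
\begin{equation}\label{eq:cone}
b=b_0a_1^{n_1}\cdots a_r^{n_r}
\end{equation}
with $n_j\geq 0$ and $b_0$ in a fixed finite subset of $A^+$. Here $|b|$ is comparable to $1+\sum n_j$. Define the homomorphism $\Delta:A\to\Rb$ by requiring that $v\mapsto bvb\inv$ multiply volumes in $V^-$ by $e^{-\Delta(b)}$.

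The Cartan decomposition gives a compact open set $\Omega\ni 1$ with $H=\Omega A^+\Omega\inv$. There are arbitrarily small compact open subgroups $J$ with an \defbold{Iwahori factorization}: $J=J^-J^+$, where $J^-:=J\cap V^-$ and $J^+:=J\cap P$, and
\[
bJ^-b\inv\leq J^-,\qquad b\inv J^+b\leq J^+,\qquad [J:J\cap bJb\inv]=e^{\Delta(b)}
\]
for all $b\in A^+$. Fix such a $J$, small enough that $|\cdot|$ is $J$-bi-invariant, $\Omega J=\Omega$, and $\Gamma\cap\omega J\omega\inv=\triv$ for all $\omega\in\Omega$. Let $X_0$ be the image of $\Omega$ in $X$. It is a finite union of $J$-orbits, all of the same measure $m_0$.

\begin{defn}
A subgroup of $\Gamma$ is \defbold{large in $H_i$} if its projection to $H_i$ is unbounded and Zariski dense.
\end{defn}

\begin{lem}\label{lem:large}
Let $\Lambda\leq\Gamma$.
\begin{enumerate}[(1)]
\item If $\Lambda$ is commensurated and has unbounded projection to $H_i$, then $\Lambda$ is large in $H_i$.
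\item If $\Lambda$ is large in $H_i$, then for every integer $R\geq 1$ there are $2^R$ elements $\lambda\in\Lambda$ with $|\lambda|\leq CR$ whose $H_i$-components have length at least $R$.
\end{enumerate}
\end{lem}
\begin{proof}
$(1)$ The identity component of the Zariski closure of the projection is non-trivial. It is normalized by the Zariski dense projection of $\Gamma$, so it is $\mathbf{H}_i$.

$(2)$ An unbounded Zariski dense subgroup of $H_i$ contains an element with an eigenvalue of absolute value greater than one; see \cite[Lemma 1]{Pr82}. So there is $t\in\Lambda$ whose powers have $H_i$-components of linearly growing length. Among the finitely generated subgroups of $\Lambda$ containing $t$, take one whose projection has Zariski closure of maximal dimension. The identity component of this closure is non-trivial and normalized by the projection of $\Lambda$, so it is $\mathbf{H}_i$. By the Tits alternative \cite{Ti72}, $\Lambda$ contains a free group of rank two. Take the elements $t^{nR}w$, where $w$ runs over the positive words of length $R$ in a basis of that group and $n$ is a large constant.
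\end{proof}

\subsection{Mixing}
A function on $X$ has \defbold{level} at most $s$ if it is invariant under an open subgroup of $J$ of index at most $e^s$. Levels are subadditive under products, and translation by $g\in H$ raises the level by at most $C|g|$. The next proposition is well known. We indicate the proof because we need it in all characteristics.

\begin{prop}\label{prop:decay}
There is $\theta>0$ such that for all real $\phi,\psi\in L^2(X)$ of level at most $s$ and all $g\in H$,
\[
\Bigl|\int\phi(xg)\psi(x)\,dm(x)-\Eb\phi\,\Eb\psi\Bigr|\leq Ce^{s-\theta|g|}\|\phi\|_2\|\psi\|_2.
\]
No closed non-amenable subgroup of $H$ has almost invariant vectors in $L^2_0(X)$.
\end{prop}
\begin{proof}
Each $H_i$ is ergodic on $X$ by irreducibility, and hence on $X\times X$ by Howe--Moore. We claim that $H_i$ has no almost invariant vectors in $L^2_0(X\times X)$. In case (b) this is property (T). In case (a), $\Gamma$ is commensurate with a congruence lattice by the arithmeticity theorem \cite[Chapter IX]{Ma91}. For a congruence lattice, a dense set of vectors in $L^2_0(X)$ has coefficients in $L^p(H)$ for some finite $p$; see \cite{Cl03} and \cite[\S3]{GMO08}. This gives the claim for such a lattice. The absence of almost invariant vectors in $L^2_0$ passes to factors and, by a lemma of Furman--Shalom \cite[\S3]{KM99}, to ergodic finite extensions. The claim follows.

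Let $\rho$ be the representation on $L^2_0(X\times X)$. Take $J_1\leq\bigcap_{\omega\in\Omega}\omega\inv J\omega$ with an Iwahori factorization, and let $e$ be the projection onto the $J_1$-fixed vectors. The map $b\mapsto e\rho(b)e$ is multiplicative on $A^+$. Suppose that $e\rho(a_j)e$ has spectral radius one, where $a_j\in H_i$. Then $a_j$ has a $J_1$-fixed eigenvector in an ultrapower of $\rho$. By Howe--Moore this vector is $H_i$-invariant, contradicting the claim. By \eqref{eq:cone}, $\|e\rho(b)e\|$ therefore decays exponentially on $A^+$. The Cartan decomposition now bounds the coefficients of $J$-fixed unit vectors of $\rho$ by $Ce^{-2\theta|g|}$.

We may assume that $\phi$ and $\psi$ have mean zero and norm one. Applying the last bound to the $J$-averages of $\phi\otimes\phi$ and $\psi\otimes\psi$ gives
\[
\int_J\int_J\Bigl(\int\phi(xjgj')\psi(x)\,dm(x)\Bigr)^2dj\,dj'\leq Ce^{-2\theta|g|}.
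\]
The inner integral equals its value at $j=j'=1$ on a set of measure at least $e^{-2s}$, which proves the inequality. It follows that a tensor power of $L^2_0(X)$ is contained in a multiple of the regular representation of $H$, and this gives the last assertion.
\end{proof}

\begin{lem}\label{lem:multi}
Let $a\in\{a_1,\dots,a_r\}$, $k\geq 1$ and $C_0>0$. There is an integer $D\geq2$ such that for all integers $R\geq 1$ and all $\psi_0,\dots,\psi_k:X\to[0,1]$ of level at most $C_0R$,
\[
\Bigl|\int\psi_0(x)\prod_{j=1}^k\psi_j\bigl(xa^{D^jR}\bigr)\,dm(x)-\prod_{j=0}^k\Eb\psi_j\Bigr|\leq e^{-C_0R}.
\]
\end{lem}
\begin{proof}
The product of the factors with index less than $j$ has level at most $CD^{j-1}R$, while $|a^{D^jR}|\geq D^jR/C$, with $C$ independent of $D$. For large $D$, Proposition~\ref{prop:decay} thus splits off the factors one at a time, starting from the last, each with error at most $e^{-C_0R}/k$.
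\end{proof}

We also need a Markov property, which requires no gaps between the events. For $b\in A^+$, call a function on $X$ \defbold{$b$-local} if it is invariant under $J\cap bJb\inv$ and supported in $X_0\cap X_0b\inv$.

\begin{lem}\label{lem:markov}
Let $b_1,\dots,b_n\in A^+$. If $\phi_j\geq 0$ is $b_j$-local for each $j$ and $\psi\geq 0$ is $J^+$-invariant, then
\[
\int\psi(xb_1\cdots b_n)\prod_{j=1}^n\phi_j(xb_1\cdots b_{j-1})\,dm(x)\leq m_0^{-n}\,\Eb\psi\prod_{j=1}^n\Eb\phi_j.
\]
\end{lem}
\begin{proof}
The function $x\mapsto\phi_n(x)\psi(xb_n)$ is again $J^+$-invariant, so by induction we may take $n=1$. The integral is then $\int\phi_1(yb_1\inv)\psi(y)\,dm(y)$. The first factor is $J^-$-invariant and supported in $X_0$, so we may replace $\psi$ by its average over $J^-$. Since $J=J^-J^+$, this is the average of $\psi$ over $yJ$, which is at most $m_0\inv\Eb\psi$ for $y\in X_0$.
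\end{proof}

\section{Exponents of actions on \tdlc groups}

In this section $\Gamma$ acts by automorphisms on a \tdlc group $M$, and $U$ is a compact open subgroup of $M$. The action preserves Haar measure, since $\Gamma$ has finite abelianization. Hence $d(K,K'):=\log[K:K\cap K']$ is a $\Gamma$-invariant metric on the orbit of $U$.

\subsection{A field of compact open subgroups}
For $x\in X$, put $\hgt(x):=\min\{|h|\mid x=\Gamma h\}$. Applying Proposition~\ref{prop:decay} to the indicator functions of $\Gamma J$ and $\{\hgt>n\}$, with $|g|=n$, shows that $m\{\hgt>n\}\leq Ce^{-\theta n}$. In particular, $\hgt\in L^2(X)$.

The group $J_n:=\bigcap_{|g|\leq n}g\inv Jg$ is open and normal in $J$, and $\Gamma\cap hJ_nh\inv=\triv$ when $|h|\leq n$. Partition $X$ into the sets $xJ$ with $x\in X_0$ and the sets $xJ_{\hgt(x)}$ with $x\notin X_0$. For each piece $xJ'$, choose $h_0$ with $x=\Gamma h_0$ and $|h_0|=\hgt(x)$, taking $h_0=1$ for the piece $\Gamma J$. Define
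\[
U_{\gamma h_0j}:=\gamma(U)\qquad(\gamma\in\Gamma,\ j\in J').
\]
The map $h\mapsto U_h$ is well defined, locally constant and $\Gamma$-equivariant. It is constant on $hJ$ whenever $\Gamma h\in X_0$.

For $x=\Gamma h$, put $d(x,g):=d(U_h,U_{hg})$. By the triangle inequality and Proposition~\ref{prop:facts}(2),
\[
d(x,gg')\leq d(x,g)+d(xg,g')\quad\text{and}\quad d(x,g)\leq C(\hgt(x)+|g|).
\]
Thus $\|d(\cdot,g)\|_2$ is bounded on compact sets, and it tends to $0$ as $g\to 1$.

\begin{defn}
The \defbold{exponent} of $a_j$ is $\ell(a_j):=\lim_n\frac1n\Eb\,d(\cdot,a_j^n)$. The \defbold{slope} of the action is $c:=\max_j\ell(a_j)/\Delta(a_j)$.
\end{defn}

Each $a_j$ is ergodic, so $\frac1nd(\cdot,a_j^n)\to\ell(a_j)$ in $L^1$ by Kingman's theorem. In view of \eqref{eq:cone},
\begin{equation}\label{eq:upper}
\Eb\bigl(d(\cdot,b)-c\Delta(b)\bigr)_+=o(|b|)\qquad(b\in A^+).
\end{equation}

\subsection{The stable subgroup}\label{sec:stable}
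Fix $a\in\{a_1,\dots,a_r\}$. For a single automorphism, Willis's scale \cite{Wi94} can be read off from the closure of a contraction group \cite{BW04}. The next lemma is a version of this fact for stationary sequences. Its proof borrows from the entropy theory of random walks \cite{KV83}.

\begin{lem}\label{lem:scale}
Let $h\mapsto K(h)$ be a locally constant $\Gamma$-equivariant choice of open subgroups $K(h)\leq U_h$ such that $\log[U_h:K(h)]$ is integrable on $X$. Put
\[
S_K(h):=\ol{\bigcup_{t\geq0}\bigcap_{n\geq t}K(ha^n)}.
\]
Then $\Eb\,b_{S_K(h)}(U_h,U_{ha})=\ell(a)$.
\end{lem}
\begin{proof}
Write $S:=S_K(h)=S_K(ha)$, $K_n:=K(ha^n)$, and $K_B:=\bigcap_{n\in B}K_n$ for $B\subseteq\Zb$. For $B$ finite and $B'$ non-empty, put $\eta(B\mid B'):=\log[K_{B'}:K_{B\cup B'}]$. This is an integrable function on $X$. It decreases as $B'$ grows, and it obeys the chain rule
\[
\eta(B_1\cup B_2\mid B')=\eta(B_1\mid B')+\eta(B_2\mid B_1\cup B').
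\]
Both $\frac1n\Eb\eta(0\mid n)$ and $\frac1n\Eb\eta(n\mid 0)$ tend to $\ell(a)$. By additivity of $b_S$ and invariance of $m$,
\[
n\,\Eb\,b_S(U_h,U_{ha})=\Eb\,b_S(K_0,K_n)=\Eb\,i_S(K_n,K_0)-\Eb\,i_S(K_0,K_n).
\]
We show that the first term on the right is $n\ell(a)+o(n)$ and that the second is $o(n)$.

For the first term, $\eta(0\mid[n,\infty))\leq i_S(K_n,K_0)\leq\eta(0\mid n)$. The chain rule and monotonicity give
\[
\eta(0\mid n)-\eta(0\mid[n,\infty))\leq\eta([0,n)\mid n)-\eta([0,n)\mid[n,\infty)).
\]
The right side has integral $\sum_{j=1}^n(e_j-e_\infty)$, where $e_j:=\Eb\eta(0\mid[1,j])$ decreases to $e_\infty:=\Eb\eta(0\mid[1,\infty))$. This sum is $o(n)$.

For the second term, $i_S(K_0,K_n)$ is the increasing limit of $\eta(n\mid\{0\}\cup[t,\infty))$ as $t\to\infty$. For every $t'\geq t>n$,
\begin{align*}
\eta(n\mid\{0\}\cup[t,\infty))\leq\eta(n\mid\{0,t'\})&=\eta(n\mid 0)+\eta(t'\mid\{0,n\})-\eta(t'\mid 0)\\
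&\leq\eta(n\mid 0)+\eta(t'\mid n)-\eta(t'\mid 0).
\end{align*}
With $\Phi_j:=\Eb\eta(j\mid 0)$, the last expression has integral $\Phi_n-(\Phi_{t'}-\Phi_{t'-n})$. Since $\Phi_j/j\to\ell(a)$, we have $\limsup_{t'}(\Phi_{t'}-\Phi_{t'-n})\geq n\ell(a)$. Hence $\Eb\,i_S(K_0,K_n)\leq\Phi_n-n\ell(a)=o(n)$.
\end{proof}

Let $L$ be the centralizer of $a$ in $H$. It is a Levi subgroup of a maximal parabolic $Q=LV_Q\geq P$ with unipotent radical $V_Q$. As $r\geq 2$, the group $L$ is not amenable. Define $\Delta_L:A\to\Rb$ in the same way as $\Delta$, with $V^-\cap L$ in place of $V^-$, and put $\Delta_Q:=\Delta-\Delta_L$. Both are non-negative on $A^+$. We have $\Delta_L(a)=0$, and $\Delta_L(a_j)>0$ for $a_j\neq a$.

Choose a countable dense subgroup $L_0\leq L$ containing $A$ and representatives of the Weyl group of $L$, and put $Q_0:=L_0V_Q$. For finite $F\subseteq L_0$ containing $1$, set $K_F(h):=\bigcap_{l\in F}U_{hl}$.

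\begin{defn}
The \defbold{stable subgroup} of $a$ at $h$ is $S(h):=\bigcap_FS_{K_F}(h)$. For $x=\Gamma h$ and $q\in Q_0$, we put $\beta(x,q):=b_{S(h)}(U_h,U_{hq})$.
\end{defn}

The map $S$ is $\Gamma$-equivariant. It is measurable for the Chabauty topology, since the set of $h$ for which $S(h)$ meets a given compact open set is built from clopen sets by countable operations. As $a$ commutes with $L$, we have $S(hl)=S(h)$ for $l\in L_0$. Moreover $|\beta|\leq d$, so Lemma~\ref{lem:scale} and dominated convergence give
\begin{equation}\label{eq:mean}
\Eb\,\beta(\cdot,a)=\ell(a).
\end{equation}

\begin{prop}\label{prop:rigid}
There is $f\in L^2(X)$ such that $1_{X_0}f$ is invariant under $J\cap Q$ and, for all $b\in A$ and almost all $x$,
\[
\beta(x,b)=\frac{\ell(a)}{\Delta(a)}\Delta_Q(b)+f(xb)-f(x).
\]
\end{prop}
\begin{proof}
Let $v\in V_Q$ and $l\in L_0$. The matrices $l\inv a^{-n}va^nl$ tend to $1$ exponentially fast, so they lie in $J_{\lceil\epsilon n\rceil}$ for some $\epsilon>0$ and all large $n$. For almost every $x=\Gamma h$ we have $\hgt(xa^nl)=o(n)$, and then $U_{hva^nl}=U_{ha^nl}$ for large $n$. Thus $S(hv)=S(h)$. It follows that $\beta(x,qq')=\beta(x,q)+\beta(xq,q')$ almost everywhere, for all $q,q'\in Q_0$.

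The map $\chi(q):=\Eb\,\beta(\cdot,q)$ is therefore a homomorphism $Q_0\to\Rb$. Its restriction to $A$ is invariant under the Weyl group of $L$, so it is a multiple of $\Delta_Q$. The multiple is $\ell(a)/\Delta(a)$ by \eqref{eq:mean}.

Let $\pi$ be the representation of $H$ on $L^2_0(X)$, and consider the cocycle $z(q):=\beta(\cdot,q)-\chi(q)$. We apply a standard argument for commuting subgroups; compare \cite{Sh00}. For $l\in L_0$ and $n\in\Zb$,
\[
(\pi(l)-1)z(a^n)=(\pi(a^n)-1)z(l).
\]
The right side is bounded uniformly in $n$, for $l$ in a bounded subset of $L_0$. Since $L$ has no almost invariant vectors and $L_0$ is dense, $z$ is bounded on $\langle a\rangle$. So there is a real $f\in L^2_0(X)$ such that the cocycle $z'(q):=z(q)-\pi(q)f+f$ vanishes on $\langle a\rangle$.

For $l\in L_0$, the vector $z'(l)$ is now $a$-invariant, hence zero. For $v\in V_Q$, we have $\|z'(v)\|=\|z'(a^{-n}va^n)\|\to 0$. Thus $z'=0$, which gives the formula. Finally, $\chi$ is bounded and hence zero on $J\cap Q_0$, and $\beta(x,q)=0$ for $x\in X_0$ and $q\in J\cap Q_0$. So $1_{X_0}f$ is invariant under $J\cap Q_0$, which is dense in $J\cap Q$.
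\end{proof}

\subsection{Shortcuts}
We come to the central argument. The second moment estimate in it is of the kind familiar from percolation on trees \cite{Ly90}.

\begin{thm}\label{thm:shortcuts}
Suppose that the slope $c$ is attained at $a\in\{a_1,\dots,a_r\}\cap H_i$. If $U$ is preserved by a subgroup $\Lambda\leq\Gamma$ that is large in $H_i$, then $c=0$.
\end{thm}
\begin{proof}
Keep the notation of Subsection~\ref{sec:stable} for this $a$. Let $R$ be a large integer. We choose constants $\delta,k_0,k,D$ in this order, all independent of $R$, and then let $R\to\infty$.

\emph{Step 1: the set of shortcuts.} On $A^+\cap H_i$ the function $\Delta_Q$ grows linearly with the length, because $V_Q$ contains the highest root subgroup of $H_i$. The $2^R$ elements given by Lemma~\ref{lem:large} lie in polynomially many sets $\omega JsJ\omega'^{-1}$ with $\omega,\omega'\in\Omega$ and $s\in A^+$. For some $\delta>0$ and all large $R$, we can therefore find $\omega,\omega',s$ and a set $\Sigma\subseteq\Lambda\cap\omega JsJ\omega'^{-1}$ with
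\[
|\Sigma|=\lceil e^{\delta R}\rceil,\qquad |s|\leq CR,\qquad \Delta_Q(s)\geq 2\delta R.
\]
Define
\[
E:=\{\Gamma h\mid h\in\omega J,\ hs\in\Sigma\omega'J\},\qquad p:=m(E).
\]
The function $1_E$ is $s$-local. Each $\lambda\in\Sigma$ contributes one coset of $J\cap sJs\inv$, and these cosets have disjoint images in $X$. So $p=m_0|\Sigma|e^{-\Delta(s)}$, and
\[
\log(1/p)=\Delta(s)-\delta R+O(1)\geq\Delta_L(s)+\delta R-O(1).
\]
For $x\in E$ and the corresponding $\lambda\in\Sigma$, the equality $\lambda(U)=U$ gives
\begin{equation}\label{eq:free}
d(x,s)=d(U_\omega,\lambda(U_{\omega'}))\leq d(U_\omega,U)+d(U,U_{\omega'})\leq C.
\end{equation}
Multiplying $s$ by a suitable non-negative power of some $a_j\neq a$, we obtain $b\in sA^+$ with $|b|\leq CR$ and
\begin{equation}\label{eq:budget}
\log(1/p)\leq\Delta_L(b)\leq\Delta(s)-\delta R+C.
\end{equation}

\emph{Step 2: the constants.} By Proposition~\ref{prop:decay}, there is $C_1$ such that $m(E\cap Eg\inv)\leq 2p^2$ whenever $|g|>C_1R$. Put $V:=J^-\cap L$, and let $\nu$ be the Haar measure on $V^-\cap L$ with $\nu(V)=1$. The set $B:=\{u\in V^-\cap L\mid |u|\leq C_1R\}$ has measure at most $e^{CR}$, while $p\leq e^{-\delta R/2}$. Choose $k_0$ so that $p^{k_0}\nu(B)\leq 1$ for all large $R$. Using \eqref{eq:budget}, next choose $k$ so that for all large $R$,
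\begin{equation}\label{eq:gain}
k\Delta(s)-(k_0+k)\Delta_L(b)-\Delta_L(s)\geq R.
\end{equation}

For $u\in V$ and $1\leq j\leq k$, put
\[
\psi_{j,u}(y):=1_E(yb^{k_0+j})\,1_E(yub^{k_0+j}).
\]
Take $C_0$ such that these functions have level at most $C_0R$ and $e^{-C_0R}\leq p^{2k}$. Let $D$ be given by Lemma~\ref{lem:multi}, and define
\[
g_j:=a^{D^jR}\,b^{k_0+j},\qquad W:=\{x\in X_0\mid xg_j\in E\text{ for }1\leq j\leq k\}.
\]
Lemma~\ref{lem:multi} shows that $m(W)\geq m_0p^k/2$ for large $R$.

\emph{Step 3: the set $W$ is well spread over the $V$-orbits.} Put $Z(x):=\int_V1_W(xu)\,d\nu(u)$. We claim that
\begin{equation}\label{eq:second}
\|Z\|_2=O(m(W)).
\end{equation}
We have $\|Z\|_2^2=\int_Vm(W\cap Wu\inv)\,d\nu(u)$. Since $a$ commutes with $u$,
\[
1_W(x)1_W(xu)=1_{X_0}(x)\prod_{j=1}^k\psi_{j,u}\bigl(xa^{D^jR}\bigr).
\]
Writing $u_j:=b^{-(k_0+j)}ub^{k_0+j}$, Lemma~\ref{lem:multi} gives
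\[
m(W\cap Wu\inv)\leq p^{2k}+\prod_{j=1}^km(E\cap Eu_j\inv).
\]
Let $j(u)$ be the largest $j\in\{1,\dots,k\}$ with $u_j\in B$, or $0$ if there is none. The factors with $j\leq j(u)$ are at most $p$, and the others are at most $2p^2$. The product is thus at most $2^kp^{2k-j(u)}$. For $j\geq 1$, \eqref{eq:budget} gives
\[
\nu\{u\in V\mid j(u)=j\}\leq e^{-(k_0+j)\Delta_L(b)}\nu(B)\leq p^{k_0+j}\nu(B)\leq p^j.
\]
Hence $\|Z\|_2^2\leq(1+2^k(k+1))p^{2k}$, proving \eqref{eq:second}.

\emph{Step 4: the function $f$ is large on $W$.} Put $g:=g_ks$, $t_0:=g_1$, and $t_j:=(g_js)\inv g_{j+1}$ for $1\leq j<k$. Each $t_j$ lies in $A^+$ and has length $O(R)$, and $g=t_0s\,t_1s\cdots t_{k-1}s$. Define
\[
\varepsilon_j(x):=\bigl(d(xt_0s\cdots t_{j-1}s,\;t_j)-c\Delta(t_j)\bigr)_+\qquad(0\leq j<k).
\]
For $x\in W$, each of the $k$ steps by $s$ starts in $E$. By \eqref{eq:free} and the triangle inequality,
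\[
\beta(x,g)\leq d(x,g)\leq c\bigl(\Delta(g)-k\Delta(s)\bigr)+kC+\sum_j\varepsilon_j(x).
\]
On the other hand, $\beta(x,g)=c\Delta_Q(g)+f(xg)-f(x)$ by Proposition~\ref{prop:rigid}. Since $\Delta(g)-\Delta_Q(g)=(k_0+k)\Delta_L(b)+\Delta_L(s)$, inequality \eqref{eq:gain} yields
\begin{equation}\label{eq:flarge}
f(x)\geq cR-kC-|f(xg)|-\sum_j\varepsilon_j(x)\qquad\text{for almost all }x\in W.
\end{equation}

The function $1_W$ is a product as in Lemma~\ref{lem:markov} for the sequence $t_0,s,\dots,t_{k-1},s$. Its factors are alternately the indicator function of $X_0\cap X_0t_j\inv$ and $1_E$. The first kind of factor stays $t_j$-local when multiplied by $(d(\cdot,t_j)-c\Delta(t_j))_+$, and $1_{X_0}|f|$ is $J^+$-invariant. Lemma~\ref{lem:markov} and \eqref{eq:upper} therefore give
\[
\int_W\varepsilon_j\,dm=o(R)\,p^k\quad\text{and}\quad\int_W|f(xg)|\,dm(x)=O(p^k).
\]
Integrating \eqref{eq:flarge}, we obtain $\int_Wf\,dm\geq(cR-o(R))\,m(W)$.

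However, $1_{X_0}f$ is invariant under $V\leq J\cap Q$. By \eqref{eq:second},
\[
\int_Wf\,dm=\int Z\,1_{X_0}f\,dm\leq\|Z\|_2\|f\|_2=O(m(W)).
\]
Letting $R\to\infty$, we conclude that $c=0$.
\end{proof}

\subsection{Actions of slope zero}
Subexponential growth can be played against property (T), as is usual in the Zimmer program; compare \cite{FM09,BFH22}.

\begin{thm}\label{thm:outer}
Suppose that every $H_i$ has rank at least two. If $U$ is preserved by a subgroup of $\Gamma$ that is large in every $H_i$, then $\Gamma$ preserves a compact open subgroup of $M$.
\end{thm}
\begin{proof}
The slope is zero by Theorem~\ref{thm:shortcuts}. By \eqref{eq:upper} and the Cartan decomposition, $\Eb\,d(\cdot,g)=o(|g|)$ on $H$. Give $U$ measure one, and let $\Pi$ be the representation of $H$ induced from the representation of $\Gamma$ on $L^2(M)$. The unit vector $v:h\mapsto 1_{U_h}$ satisfies
\[
\langle\Pi(g)v,v\rangle=\Eb\,e^{-d(\cdot,g)}\geq e^{-o(|g|)}
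\]
by Jensen's inequality. For every compactly supported probability measure $\sigma$ on $H$, we get $\langle\Pi(\sigma)^nv,v\rangle\geq e^{-o(n)}$, so $\|\Pi(\sigma)\|=1$. By property (T), $\Pi$ has a non-zero invariant vector. Hence $\Gamma$ fixes a non-zero vector of $L^2(M)$, and Lemma~\ref{lem:invariant} applies.
\end{proof}

When $H$ lacks property (T), we shall use property (T) of a completion of $\Gamma$ instead. This calls for a uniform estimate.

\begin{prop}\label{prop:almost}
Suppose that $\Gamma$ is cocompact and $|I|\geq 2$. Suppose also that the action on $M$ factors through a homomorphism with dense image from $\Gamma$ to a \tdlc group $G$ that acts continuously on $M$. If the slope is zero, then $G$ has almost invariant vectors in $L^2(M)$.
\end{prop}
\begin{proof}
We first show that $\sup_xd(x,a^n)=o(n)$ for each $a=a_j$. Say $a\in H_i$. Given $\epsilon>0$, choose $t$ such that $\phi:=d(\cdot,a^t)$ has $\Eb\phi<\epsilon t$. As $X$ is compact, $\phi$ is invariant under a compact open subgroup $J'\times J''$ with $J'\leq H_i$ and $J''\leq H_{I\setminus\{i\}}$. For $l\in H_{I\setminus\{i\}}$, the number $\int_{J''}\phi(xul)\,du$ is the average of $\phi(\cdot\,l)$ over the orbit $x(J'\times J'')$. There are finitely many such orbits, so by Proposition~\ref{prop:decay} we can choose $l$ to make this number less than $\epsilon t$ for all $x$. Since $ul$ commutes with $a$,
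\[
d(x,a^{tn})\leq C|l|+\sum_{0\leq n'<n}\phi(xa^{tn'}ul)\qquad(u\in J''),
\]
and averaging over $u$ gives $d(x,a^{tn})\leq C|l|+\epsilon tn$. The claim follows. By \eqref{eq:cone} and the Cartan decomposition, $d(U,\gamma(U))=o(|\gamma|)$ for $\gamma\in\Gamma$.

Let $O$ be a compact open subgroup of $G$ preserving $U$. Let $\sigma$ be a symmetric $O$-bi-invariant probability measure whose support is compact, contains $O$ and generates $G$. By density, the support lies in $\Theta O$ for a finite set $\Theta$ of images of elements of $\Gamma$, so $\sigma^{*n}$ is supported in $\Theta^nO$. For the representation $\pi$ on $L^2(M)$, we deduce that $\langle\pi(\sigma)^n1_U,1_U\rangle\geq e^{-o(n)}$. Thus $\|\pi(\sigma)\|=1$, and $\pi$ has almost invariant vectors.
\end{proof}

\section{Property (T) for completions}

In this section we are in case (a). The arguments develop Shalom's approach to the normal subgroup theorem through reduced cohomology \cite{Sh00}.

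\subsection{Harmonic cocycles}\label{sec:harmonic}
Let $G$ be a unimodular \tdlc group, $O$ a compact open subgroup, and $N$ a compactly generated closed normal subgroup. Let $\pi$ be a unitary representation of $G$ on $\mc{H}$, and write $\partial v(g):=\pi(g)v-v$. The group $G$ acts on continuous cocycles $z:N\to\mc{H}$ by $(g\cdot z)(n):=\pi(g)z(g\inv ng)$. We have
\[
g\cdot\partial v=\partial(\pi(g)v)\quad\text{and}\quad n\cdot z=z+\partial(z(n))\qquad(g\in G,\ n\in N).
\]
Let $\mc{Z}=\mc{Z}(\pi)$ be the space of $O$-fixed cocycles. For $z\in\mc{Z}$, the second identity shows that $z$ restricts to a homomorphism on the compact group $N\cap O$, so $z$ vanishes there. Thus $z$ extends uniquely to a cocycle on $NO$ that vanishes on $O$.

Choose a compact open symmetric generating set of $N$ that is invariant under conjugation by $O$ and multiplication by $N\cap O$. Let $\sigma$ be the normalized Haar measure on this set. The norm of $L^2(\sigma,\mc{H})$ makes $\mc{Z}$ a Hilbert space. The operator $\partial:\mc{H}^O\to\mc{Z}$ has norm at most $2$, and its adjoint is $\partial^*z=-2\int z\,d\sigma$. The \defbold{harmonic part} $z_{\mathrm h}$ of $z$ is its projection to $\ker\partial^*$. The measure $\alpha:=\frac12(\delta_1+\sigma)$ acts on $\mc{Z}$ as the positive contraction $1-\frac14\partial\partial^*$, so
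\begin{equation}\label{eq:heat}
\|\alpha^k\cdot z\|\text{ decreases to }\|z_{\mathrm h}\|\text{ as }k\to\infty.
\end{equation}

\begin{lem}\label{lem:restrict}
A dense subgroup of $NO$ has a finite subset $\Theta$, independent of $\pi$, such that $\|z_{\mathrm h}\|\leq\max_{\gamma\in\Theta}\|z(\gamma)+\partial v(\gamma)\|$ for all $z\in\mc{Z}$ and all $v\in\mc{H}$.
\end{lem}
\begin{proof}
The convolution of $\sigma$ with the Haar measure of $O$ is symmetric. Cut its support into finitely many open sets on which $gO$ and $g\inv O$ are both constant. Move the mass of each set to a point of the dense subgroup in that set, and symmetrize. The result is a finitely supported symmetric measure $\sigma'$ with the same image in $NO/O$ as $\sigma$.

Inner products of elements of $\mc{Z}$ are the same in $L^2(\sigma')$ as in $L^2(\sigma)$. Moreover, $\langle z_{\mathrm h},\partial v\rangle_{\sigma'}=-2\langle\int z_{\mathrm h}\,d\sigma',v\rangle=0$ for every $v\in\mc{H}$. So $\langle z_{\mathrm h},z+\partial v\rangle_{\sigma'}=\|z_{\mathrm h}\|^2$, and we can take $\Theta$ to be the support of $\sigma'$.
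\end{proof}

\begin{prop}\label{prop:T}
Suppose that $|I|\geq 2$ and that $\Lambda\leq\Gamma$ is commensurated with unbounded projection to every $H_i$. Then the Schlichting completion $G$ has property (T).
\end{prop}
\begin{proof}
The group $G$ is compactly generated and unimodular. If it fails to have property (T), then by \cite[Theorem 6.1]{Sh00} it has an irreducible unitary representation $\pi$ with non-zero reduced first cohomology. Taking $N=G$, we find $z\in\mc{Z}$ with $z_{\mathrm h}\neq 0$. By Lemma~\ref{lem:restrict}, the reduced cohomology of $\Gamma$ with coefficients in $\pi$ is non-zero as well.

For an irreducible cocompact lattice in a product, this implies that a non-zero subrepresentation of $\pi|_\Gamma$ extends to a representation of $H$ factoring through one $H_i$; see \cite[Theorem 4.1]{Sh00}. By density, this subrepresentation is all of $\pi$. Some non-zero vector is fixed by an open subgroup of $G$, hence by a subgroup of finite index in $\Lambda$. The Howe--Moore theorem now forces $\pi$ to be trivial, which is impossible because $\Gamma$ has finite abelianization.
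\end{proof}

\subsection{A relative property (T)}
A commensurated subgroup that is unbounded in just one factor, of rank one, requires a finer statement.

\begin{prop}\label{prop:relT}
Suppose that $\Gamma$ is torsion-free and $H=H_1\times H'$, where $H_1$ has rank one. Let $G$ be a \tdlc group containing $\Gamma$ as a dense subgroup, and suppose that the projection $\Gamma\to H'$ extends to a continuous open surjection $G\to H'$ with kernel $N$. Then $N$ is compactly generated, and every unitary representation of $G$ with almost invariant vectors has a non-zero $N$-invariant vector.
\end{prop}
\begin{proof}
Let $T$ be the Bruhat--Tits tree of $H_1$. For a compact open subgroup $O'$ of $G$, the group $\Gamma_{O'}:=\Gamma\cap NO'$ is dense in $NO'$ and acts freely and cocompactly on $T$. In particular, $NO'$ and its cocompact subgroup $N$ are compactly generated. The group $\Gamma\cap O'$ is infinite and bounded in $H'$, so it is unbounded in $H_1$. Fix a compact open subgroup $O$ and adopt the notation of Subsection~\ref{sec:harmonic}.

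\emph{Step 1: an invariant seminorm on cocycles.} Let $\pi$ be a unitary representation of $G$ on $\mc{H}$. Consider the $\mc{H}$-valued functions on the vertices of $T$, and the antisymmetric $\mc{H}$-valued functions on its oriented edges, that are equivariant under some $\Gamma_{O'}$. Give them the mean square norm over $\Gamma_{O'}\backslash T$, and let $\mc{C}^0$ and $\mc{C}^1$ be the completions. The group $\Gamma$ acts unitarily on both by $(\gamma F)(y):=\pi(\gamma)F(\gamma\inv y)$, and this action commutes with the gradient $\nabla:\mc{C}^0\to\mc{C}^1$. Put $\mc{E}:=\mc{C}^1/\ol{\nabla\mc{C}^0}$.

Let $z$ be a cocycle on $N$ fixed by some $O'$. It defines an affine action of $\Gamma_{O'}$ on $\mc{H}$. Choose a function $F$ on the vertices that is equivariant for this affine action. The class $[z]$ of $\nabla F$ in $\mc{E}$ depends only on $z$, and the map $z\mapsto[z]$ is linear and $\Gamma$-equivariant. As $\Gamma$ is dense and these cocycles have open stabilizers, the seminorm $\|[z]\|$ is $G$-invariant. So $G$ acts unitarily on the closure of the set of classes $[z]$.

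There is $\kappa\geq1$, independent of $\pi$, such that
\begin{equation}\label{eq:compare}
\kappa\inv\|z_{\mathrm h}\|\leq\|[z]\|\leq\kappa\|z_{\mathrm h}\|\qquad(z\in\mc{Z}).
\end{equation}
For the upper bound, let $F$ vanish on a set of representatives for $\Gamma_O\backslash T$, and note that $[\partial v]=0$ for $v\in\mc{H}^O$. For the lower bound, averaging over $\Gamma_O$ shows that $\|[z]\|$ is the infimum of $\|\nabla F\|$ over the affinely $\Gamma_O$-equivariant $F$. If $v$ is the value of such an $F$ at a base vertex $y$, then $z(\gamma)+\partial v(\gamma)=F(\gamma y)-F(y)$ for $\gamma\in\Gamma_O$, and Lemma~\ref{lem:restrict} applies.

\emph{Step 2: there are no non-zero $\Gamma$-invariant vectors in $\mc{E}$.} An invariant vector is represented by an invariant $\xi\in\mc{C}^1$ orthogonal to $\nabla\mc{C}^0$. The $\Gamma_O$-fixed vectors of $\mc{C}^1$ are genuine functions, so $\xi$ is a $\Gamma$-equivariant function on edges with zero divergence.

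The inner products $\langle\xi(e),\xi(e')\rangle$ are $H_1$-invariant, since $\Gamma$ projects densely to $H_1$. Hence the action of $\Gamma$ on the closed span of the values of $\xi$ extends to a representation of $H_1$. Within this span, the orthogonal complement of the $H_1$-fixed vectors is $\Gamma$-invariant, and thus $G$-invariant. If it were non-zero, it would contain a non-zero vector fixed by some $\Gamma\cap O'$, contrary to the Howe--Moore theorem. So $\xi$ is constant on $H_1$-orbits of edges, and in particular on the edges leaving any given vertex. Having zero divergence, $\xi$ vanishes.

\emph{Step 3: a uniform contraction.} Let $\tau$ be the convolution square of a symmetric $O$-bi-invariant probability measure whose support is compact, contains $O$ and generates $G$. By Step 2 and the spectral theorem, $\|[\tau^j\cdot z]\|$ decreases to $0$ for every $z\in\mc{Z}$. We claim that there are $j$ and $k$ such that
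\begin{equation}\label{eq:contract}
\|\alpha^k\tau^j\cdot z\|\leq\tfrac12\|z\|\qquad\text{for all $\pi$ and all $z\in\mc{Z}(\pi)$.}
\end{equation}

A sequence of unit vectors $z_n\in\mc{Z}(\pi_n)$ has an ultralimit $z\in\mc{Z}(\pi_\infty)$, where $\pi_\infty$ is the part of the ultraproduct generated by the vectors with open stabilizer. For fixed $j$ and $k$, the norm $\|\alpha^k\tau^j\cdot z_n\|$ is computed by finite sums, so its ultralimit is $\|\alpha^k\tau^j\cdot z\|$.

Suppose we could choose $z_n$ with $\|(\tau^n\cdot z_n)_{\mathrm h}\|>\frac14$ for every $n$. By \eqref{eq:heat} and \eqref{eq:compare}, $\|\alpha^k\tau^j\cdot z_n\|\geq\frac14\kappa^{-2}$ for all $k$ and all $j\leq n$. The ultralimit would then satisfy $\|(\tau^j\cdot z)_{\mathrm h}\|\geq\frac14\kappa^{-2}$ for all $j$, which is absurd. So there is $j$ such that $\|(\tau^j\cdot z)_{\mathrm h}\|\leq\frac14\|z\|$ for all $\pi$ and $z$. If \eqref{eq:contract} failed for this $j$ and every $k$, a second ultralimit would, by \eqref{eq:heat}, give a unit vector with $\|(\tau^j\cdot z)_{\mathrm h}\|\geq\frac12$. The claim follows.

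\emph{Step 4.} Suppose that $\pi$ has almost invariant vectors. The operator $\Psi:=\pi(\alpha^k\tau^j\alpha^k)$ on $\mc{H}^O$ is positive and has norm one, and $\|\partial\Psi v\|\leq\frac12\|\partial v\|$ by \eqref{eq:contract}. Take $v\neq 0$ in the spectral subspace of $\Psi$ for $[\frac34,1]$. For each $n$, we can write $v=\Psi^nv_n$ with $\|v_n\|\leq(\frac43)^n\|v\|$. Then $\|\partial v\|\leq 2(\frac23)^n\|v\|$ for all $n$, so $v$ is $N$-invariant.
\end{proof}

\section{Commensurated subgroups}

\subsection{The case of a tree lattice}
The first half of the next proof, which excludes a discrete quotient, is close to arguments of Fisher--Mj--van Limbeek \cite{FMvL}. The second half excludes a simple quotient.

\begin{prop}\label{prop:tree}
In case (a), suppose that $H=H_1\times H'$, where $H_1$ has rank one. Then every infinite commensurated subgroup $\Lambda$ of $\Gamma$ with bounded projection to $H'$ is standard.
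\end{prop}
\begin{proof}
We may pass to subgroups of finite index, so assume that $\Gamma$ is torsion-free. By the normal subgroup theorem, $\Gamma$ then embeds in each $H_i$.

The closure $K$ of the image of $\Lambda$ in $H'$ is open. Indeed, an open subgroup of $K$ is a product of pro-$p$ groups $K_p$, where $K_p$ lies in the product of the $p$-adic factors of $H'$. The $\Qb_p$-Lie algebra of $K_p$ is normalized by the dense image of $\Gamma$, so it is an ideal. It projects non-trivially to each simple $p$-adic factor, since $\Lambda$ has infinite image there. It is thus the whole Lie algebra.

Let $G$ be the closure of $\Gamma$ in the product of the Schlichting completion with $H'$. The closure $O$ of $\Lambda$ in $G$ is compact and open, satisfies $\Gamma\cap O=\Lambda$, and maps onto $K$. So $G\to H'$ is an open surjection, and its kernel $N$ is compactly generated by Proposition~\ref{prop:relT}. As
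\[
[\Gamma\cap(H_1\times K):\Lambda]=[NO:O],
\]
it suffices to prove that $N$ is compact. Suppose that it is not.

Assume first that $N$ has an infinite discrete quotient. By Theorem~\ref{thm:CM}(1), the non-compact group $N/\Res(N)$ has a compact open normal subgroup. Its $G$-conjugates generate a subgroup $N_1/\Res(N)$ that is a directed union of compact open subgroups. This subgroup has infinite index, since otherwise it would be compactly generated and hence compact. So $N/N_1$ is an infinite, finitely generated, discrete normal subgroup of $G/N_1$. Its centralizer $Y$ is open and normal, and $Y$ has finite index by the normal subgroup theorem for $\Gamma$. As $H'$ has no proper open subgroup of finite index, $Y$ is a central extension of $H'$ by the infinite, finitely generated abelian group $Y\cap(N/N_1)$. The continuous cohomology $\mathrm{H}^2(H',\Rb)$ vanishes \cite[Chapter X]{BoW00}, so a non-zero homomorphism from this abelian group to $\Rb$ extends continuously to $Y$. A subgroup of finite index in $\Gamma$ then has infinite abelianization, a contradiction.

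Theorem~\ref{thm:CM}(2) therefore applies. After replacing $G$ by an open subgroup of finite index, and $\Gamma$, $\Lambda$, $O$ and $N$ by their intersections with it, we obtain a topologically simple group $M$, neither compact nor discrete, on which $G$ acts continuously and such that $N$ induces all inner automorphisms of $M$. Let $U$ be an $O$-invariant compact open subgroup of $M$.

We claim that $\ell(a)=0$ for each $a\in\{a_1,\dots,a_r\}\cap H'$. The centralizer $L$ of $a$ contains $H_1$. The stable subgroup $S(h)$ is invariant under right translation by a dense subgroup of $L$, so up to a null set it depends only on the $H'$-coordinate of $h$. We may thus regard $S$ as a measurable function on $G$ that is right $N$-invariant. The map $g\mapsto g\inv(S(g))$ is invariant under left translation by the dense subgroup $\Gamma$, so it is almost everywhere equal to a fixed closed subgroup $S_0$. Replacing $g$ by $gn$ with $n\in N$ shows that $S_0$ is $N$-invariant. Hence $S_0$ is $\triv$ or $M$. In either case $\beta(\cdot,a)=0$, and the claim follows from \eqref{eq:mean}.

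The slope of the action on $M$ is consequently attained in $H_1$. The group $\Lambda$ preserves $U$ and is large in $H_1$ by Lemma~\ref{lem:large}, so the slope is zero by Theorem~\ref{thm:shortcuts}. Propositions~\ref{prop:almost} and \ref{prop:relT} now provide a non-zero $N$-invariant vector in $L^2(M)$. By Lemma~\ref{lem:invariant}, $M$ has a compact open normal subgroup, which is the desired contradiction.
\end{proof}

\subsection{The general case}

\begin{thm}\label{thm:main}
Let $\Gamma$ be an irreducible lattice in $H$, where $H$ has rank at least two. Suppose that every $k_i$ has characteristic zero or that every $H_i$ has rank at least two. Then every commensurated subgroup $\Lambda$ of $\Gamma$ is standard.
\end{thm}
\begin{proof}
Let $I_0$ be the set of $i$ for which $\Lambda$ has unbounded projection to $H_i$. If $I_0=\emptyset$, then $\Lambda$ is finite. If $H_{I_0}$ has rank one, then we are in case (a), and Proposition~\ref{prop:tree} applies.

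Suppose that $H_{I_0}$ has rank at least two, and let $K$ be a compact open subgroup of $H_{I\setminus I_0}$. A subgroup of finite index in $\Lambda$ lies in $\Gamma\cap(H_{I_0}\times K)$, and the latter group maps with finite kernel onto an irreducible lattice in $H_{I_0}$. We may therefore assume that $I_0=I$, and we must show that $\Lambda$ has finite index. By Lemma~\ref{lem:large}, $\Lambda$ is large in every $H_i$.

Let $\Gamma$ act by conjugation on the Schlichting completion $G$, and let $U$ be the closure of the image of $\Lambda$. Then $\Lambda$ preserves $U$. If every $H_i$ has rank at least two, Theorem~\ref{thm:outer} shows that $\Gamma$ normalizes a compact open subgroup of $G$. Otherwise we are in case (a) with $|I|\geq 2$. The slope is zero by Theorem~\ref{thm:shortcuts}, so Propositions~\ref{prop:almost} and \ref{prop:T} give a non-zero vector of $L^2(G)$ that is invariant under conjugation. Lemma~\ref{lem:invariant} then leads to the same conclusion.

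The preimage of this compact open subgroup is a normal subgroup of $\Gamma$ that is commensurate with the infinite group $\Lambda$. By the normal subgroup theorem, $\Lambda$ has finite index.
\end{proof}

\begin{cor}\label{cor:dense}
Let $\Gamma$ be as in Theorem~\ref{thm:main} and let $\Gamma\to G$ be a homomorphism with dense image to a \tdlc group. Then either $G$ is discrete and the kernel is finite, or $G$ has a compact normal subgroup $C$ such that $G/C\simeq H_{I_1}/\mathrm{Z}(H_{I_1})$ for some $I_1\subsetneq I$.
\end{cor}
\begin{proof}
Let $U$ be a compact open subgroup of $G$. Its preimage $\Lambda$ is commensurate with some $\Gamma\cap(H_{I_0}\times K)$. If $I_0=\emptyset$, then $\Lambda$ and $U$ are finite, giving the first alternative.

Otherwise, put $I_1:=I\setminus I_0$ and let $\tilde{G}$ be the closure of the image of $\Gamma$ in $G\times H_{I_1}$. The preimages of $U$ and of $K$ in $\tilde{G}$ are the closures of the images of $\Lambda$ and of $\Gamma\cap(H_{I_0}\times K)$, so both are compact. The projections of $\tilde{G}$ to $G$ and to $H_{I_1}$ are thus proper with dense image, and hence surjective with compact kernel. The kernel of $\tilde{G}\to G$ is a compact normal subgroup of $H_{I_1}$, so it is central. We obtain a continuous surjection $G\to H_{I_1}/\mathrm{Z}(H_{I_1})$ with compact kernel.
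\end{proof}

\begin{thebibliography}{99}

\bibitem{BW04} U. Baumgartner and G. A. Willis, \emph{Contraction groups and scales of automorphisms of totally disconnected locally compact groups}, Israel J. Math. \textbf{142} (2004), 221--248.

\bibitem{BL89} G. M. Bergman and H. W. Lenstra, Jr., \emph{Subgroups close to normal subgroups}, J. Algebra \textbf{127} (1989), 80--97.

\bibitem{BoW00} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., 2000.

\bibitem{BFH22} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. \textbf{196} (2022), 891--940.

\bibitem{CM11} P.-E. Caprace and N. Monod, \emph{Decomposing locally compact groups into simple pieces}, Math. Proc. Cambridge Philos. Soc. \textbf{150} (2011), 97--128.

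\bibitem{Cl03} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. \textbf{151} (2003), 297--328.

\bibitem{FMvL} D. Fisher, M. Mj and W. van Limbeek, \emph{Commensurators of normal subgroups of lattices}, arXiv:2202.04027.

\bibitem{FM09} A. Furman and N. Monod, \emph{Product groups acting on manifolds}, Duke Math. J. \textbf{148} (2009), 1--39.

\bibitem{GMO08} A. Gorodnik, F. Maucourant and H. Oh, \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), no.~3.

\bibitem{HM79} R. E. Howe and C. C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem{KV83} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{KM99} D. Y. Kleinbock and G. A. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999), 451--494.

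\bibitem{LMR00} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000), 5--53.

\bibitem{Ly90} R. Lyons, \emph{Random walks and percolation on trees}, Ann. Probab. \textbf{18} (1990), 931--958.

\bibitem{Ma91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Pr82} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982), 197--202.

\bibitem{RW18} C. D. Reid and P. R. Wesolek, \emph{The essentially chief series of a compactly generated locally compact group}, Math. Ann. \textbf{370} (2018), 841--861.

\bibitem{Sh00} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{SVW26} Y. Shalom, T. N. Venkataramana and G. A. Willis, \emph{The Margulis--Zimmer conjecture for non-uniform arithmetic groups}, arXiv:2607.17078.

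\bibitem{SW13} Y. Shalom and G. A. Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. \textbf{23} (2013), 1631--1683.

\bibitem{Ti72} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem{Ve87} T. N. Venkataramana, \emph{On Zariski dense subgroups of arithmetic groups}, J. Algebra \textbf{108} (1987), 325--339.

\bibitem{Wi94} G. A. Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. \textbf{300} (1994), 341--363.

\end{thebibliography}

\end{document}
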